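\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}\newcommand{\sA}{\mathscr A}
\newcommand{\fo}{\mathfrak o}\newcommand{\fa}{\mathfrak a}\newcommand{\fP}{\mathfrak P}
\newcommand{\one}{\mathbf 1}\newcommand{\alg}{\mathrm{alg}}\newcommand{\cyc}{\chi_{\rm cyc}}
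\newcommand{\Katz}{L^{\rm Katz}_{p,\chi}}\newcommand{\RG}{\mathbf R\Gamma}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Eis}{Eis}\DeclareMathOperator{\Eu}{Eu}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title{Tame derivatives, exceptional zeros and the main conjecture for CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Iwasawa main conjecture, in equivariant form, for every CM field of degree at least four, every odd prime $p$ and every $p$-ordinary CM type. No hypothesis of Leopoldt type and no condition on ramification or class numbers is imposed. It follows that the theorem of B\"uy\"ukboduk and Sakamoto on exceptional zeros holds for the Katz $p$-adic $L$-function itself, whose leading term is a multiple of their universal $\mathcal L$-invariant.
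\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $p$ be an odd prime and fix an identification of $\CC$ with $\CC_p$. Throughout, $K$ is a CM field, $c$ is its complex conjugation and $F\neq\QQ$ is the fixed field of $c$. Our only standing hypothesis is that
\begin{enumerate}
\item[\bf (ord)] the $p$-adic primes of $F$ are split in $K/F$.
\end{enumerate}
Choose a set $\Sigma$ containing exactly one prime of $K$ above each of them, and let $\Gamma_\infty$ be the Galois group of the maximal $\ZZ_p$-power extension of $K$. To a character $\chi$ of finite order, Katz \cite{Ka} and Hida--Tilouine \cite{HT93} attach a measure $\Katz$ on $\Gamma_\infty$. Write $\sA$ for the augmentation ideal and put
\[
e:=\#\{v\in\Sigma^c:\chi_v=\one\}.
\]

For $\chi\ne\one$ of order and conductor prime to $p$, B\"uy\"ukboduk and Sakamoto prove that the \emph{algebraic} $p$-adic $L$-function $L^\alg_{p,\chi}$ lies in $\sA^e$, and that it lies outside $\sA^{e+1}$ under the $\Sigma$-Leopoldt conjecture \cite[Theorems 1.1 and 1.2]{BS}. To draw the same conclusions for $\Katz$, they assume the main conjecture for $K$ \cite[Conjecture 2.13 and Corollary 1.4]{BS}. The purpose of this article is to prove that conjecture.

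\subsection{Synopsis of results}
\subsubsection{The main conjecture}
Let $S\supset\Sigma^c$ be a finite set of primes disjoint from $\Sigma$, and let $G_{K,S}$ be the Galois group of the maximal \emph{abelian} extension of $K$ unramified outside $S\cup\Sigma$. Let $\theta_{K,S}$ be the Katz measure on $G_{K,S}$, and let $\theta^\alg_{K,S}$ generate the Fitting ideal of the second cohomology of the Selmer complex. These are defined in \S\ref{ss:statements}, and the coefficient ring $W$ in \S\ref{ss:notation}.

\begin{theorem}\label{thm:main}
The elements $\theta_{K,S}$ and $\theta^\alg_{K,S}$ generate the same ideal of $W[[G_{K,S}]]$. In particular, for every character $\chi$ of finite order,
\[
\big([\cO_K^\times:\cO_F^\times]^{-1}\,(\Katz)^\iota\big)=\big(L^\alg_{p,\chi}\big),
\]
where $\iota$ is induced by inversion on $\Gamma_\infty$.
\end{theorem}

\begin{remark}
The index is part of the customary normalization of $\Katz$. It is prime to $p$ unless $\mu_p\subset K$, and in that case the theorem shows that it has to be divided out.
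\end{remark}

\subsubsection{Exceptional zeros}
Let $\chi\neq\one$ have any order and conductor. Consider the $\chi$-part of the $\Sigma^c$-units of the field cut out by $\chi$, tensored with $\overline\QQ_p$, and let $\cU_\chi$ be the kernel of its localization at $\Sigma$. The \emph{$\Sigma$-Leopoldt conjecture for $\chi$} says that $\cU_\chi$ meets the $\chi$-part of the units trivially. When it holds, $\cU_\chi$ has a basis $(u_v)$ dual to the valuations at the $e$ exceptional primes, and the universal $\mathcal L$-invariant of \cite{BS} is
\[
\mathcal L^{\rm Gal}_\Sigma=\det\big(\rec_v(u_{v'})-1\big)\in\sA^e/\sA^{e+1}\otimes\QQ .
\]
Let $K_0$ be the $\ZZ_p$-extension of \S\ref{ss:notation}. Let $L^*_\chi$ be the value at $\one$ of the restriction of $\Katz$ to $K_0$ divided by $\prod({\rm Frob}_v-1)$, the product being over the exceptional primes.

\begin{theorem}\label{thm:zeros}\leavevmode
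\begin{enumerate}
\item[i)] $\Katz\in\sA^e$.
\item[ii)] Along a $\ZZ_p$-extension with group $\Gamma$, the order of vanishing is exactly $e$ if and only if the reciprocity maps at the exceptional primes define an injection $\cU_\chi\to(\Gamma\otimes\overline\QQ_p)^e$.
\item[iii)] $L^*_\chi\neq0$ if and only if the $\Sigma$-Leopoldt conjecture holds for $\chi$. In that case
\[
\Katz\equiv L_\chi^*\cdot\mathcal L^{\rm Gal}_\Sigma \pmod{\sA^{e+1}}\qquad\text{and}\qquad\Katz\notin\sA^{e+1}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
We do not prove the $\Sigma$-Leopoldt conjecture, to which the expected order of vanishing is equivalent when $e=0$. It would follow from the algebraic independence of $p$-adic logarithms, a proof of which has recently been claimed (see the account in \cite{Fe}); we make no use of this. Nor do we prove the Stark-type formula for $L^*_\chi$ predicted in \cite{BS22} and \cite[Conjecture 4]{BH}.
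\end{remark}

\subsubsection{Earlier work}
For imaginary quadratic fields, the main conjecture was proved by Rubin \cite{Ru} with elliptic units. For general $K$, its anticyclotomic part has been studied by Hida--Tilouine \cite{HT93,HT94}, Hida \cite{Hi06} and Lee \cite{Le}. The closest result in all variables is due to Hsieh \cite{Hs}. He proves that $(\Katz)^\iota$ divides $L^\alg_{p,\chi}$ under hypotheses which include $p\nmid3h_K^-D_F$, and obtains equality in certain cases that come from an imaginary quadratic field. Under similar conditions on $p$ and two Leopoldt hypotheses, Betina and Hsieh \cite{BH} characterize the vanishing of $\Katz$ at $\one$, and compute its first derivative for anticyclotomic $\chi$.

\subsubsection{Method}
In \S\ref{sec:cnf} we show that, over every finite extension of $K$, the analytic and algebraic measures have the same leading term at the \emph{trivial} character. This refined class number formula is modelled on Colmez's residue formula \cite{Co} and on Gross's conjecture \cite{Gr}. Its proof uses the coherent Eisenstein classes of Kings--Sprang \cite{KS} and the local cocycles of Spie{\ss} and Dasgupta \cite{Sp,DS}; for the link with Euler classes, compare \cite{BCG}.

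In \S\S\ref{sec:ultra}--\ref{sec:twist} we add tame primes, using Chebotarev arguments in the style of \cite{MR} and Sweeting's ultraprimes \cite{Sw}. The class number formula becomes an identity between two products of polynomials indexed by characters, and the algebraic factors can be made irreducible. Unique factorization then gives the main conjecture up to replacing each character $\psi$ by $\psi^a$, for a single $a\in\widehat\ZZ^\times$. In \S\ref{sec:remove} we show that $a=1$. That step uses the only automorphic input, a theorem of Hida and Tilouine.

\subsection{Notation and set up}\label{ss:notation}
Reciprocity maps are normalized arithmetically, and $\doteq$ means equality up to a unit. Let $W$ be a finite extension of $W(\overline{\mathbb F}_p)$ over which there is an abelian scheme $A$ with complex multiplication by $\cO_K$ of type $\Sigma$ and period lattice $\cO_K$. We adjoin values of characters to $W$ as needed.

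For a finite extension $k/K$, a set of primes of $K$ also denotes the set above it in $k$. Put $d=[k:\QQ]/2$, $k_\Sigma=\prod_{v\in\Sigma}k_v$, $\fo=\cO_{k_\Sigma}$ and $U=\fo^\times$. The letter $\sigma$ runs over the $d$ embeddings of $k$ that induce $\Sigma$, and $\Nm=\prod\sigma$. Write $\cO_{k,S}^\times=\mu\times\Delta$, with $\mu$ finite of order $w$ and $\Delta$ free of rank $d-1+\#S$. The ring $W[[G_{k,S}]]$ is a product of complete Noetherian local rings, and we work factor by factor.

Fix $j\geq3$ such that $\Nm^j$ is trivial on $\cO_K^\times$, and an unramified Hecke character $\lambda_0$ of $K$ with infinite component $\Nm^j$. A character of $G_{k,S}$ has \emph{weight $j$} if it is the $p$-adic avatar of $\lambda_0\circ N_{k/K}$ times a character of finite order. Let $\ell_0:G_K\to\ZZ_p$ be a non-zero multiple of the logarithm of the avatar of $\lambda_0$. It cuts out a $\ZZ_p$-extension $K_0$ unramified outside $\Sigma$. For every $v\notin\Sigma$ we have $\ell_0(v):=\ell_0({\rm Frob}_v)\neq0$, since $\lambda_0(v)$ is a $p$-adic unit and not a root of unity.

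Identify the formal group of $A$ with $\cO_{K_\Sigma}\otimes\widehat{\mathbb G}_m$, so that the complex torsion point $x/p^n$ corresponds to $x\otimes e^{2\pi i/p^n}$. The complex and $p$-adic coordinates on the Lie algebra are related by $z_\sigma=\Omega_\sigma t_\sigma$. Put $\Omega=\prod\Omega_\sigma$.

\section{Eisenstein classes and a refined class number formula}\label{sec:cnf}
Our goal in this section is Theorem~\ref{thm:cnf}. The field $k$ is any finite extension of $K$.

\subsection{The two measures}\label{ss:statements}
For a character $\psi$ of $G_{k,S}$, consider the Selmer complex
\[
{\rm Cone}\Big(\RG(k^{S\cup\Sigma}/k,\psi(1))\longrightarrow\bigoplus_{v\in\Sigma}\RG(k_v,\psi(1))\Big)[-1],
\]
where $k^{S\cup\Sigma}$ is the maximal extension unramified outside $S\cup\Sigma$. It commutes with base change and is represented by a square matrix in degrees $1$ and $2$; the proofs of \cite[Proposition 2.7, Lemma 2.9]{BS} apply to any $k$. For the tautological character $\Psi$, let $\theta^\alg_{k,S}\in\ZZ_p[[G_{k,S}]]$ be the determinant of this matrix. It is defined up to a unit.

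Let $\gamma$ be Tate's local gamma factor for the additive character $\mathbf e\circ{\rm Tr}$, where $\mathbf e(p^{-n})=e^{2\pi i/p^n}$, and the self-dual measure.

\begin{proposition}\label{prop:interp}
There is a unique $\theta_{k,S}\in W[[G_{k,S}]]$ such that, for every $\psi$ of weight $j$ with complex avatar $\lambda$,
\begin{equation}\label{eq:interp}
\theta_{k,S}(\psi)=\Gamma(j)^d\,\Omega^{j[k:K]}\prod_{v\in\Sigma}\gamma(1,\lambda_v^{-1})\cdot L^{S\cup\Sigma}(\lambda,0).
\end{equation}
\end{proposition}

Uniqueness is clear, and existence is proved in \S\ref{ss:interp}. The right side never vanishes, so $\theta_{k,S}$ is not a zero-divisor. For $k=K$, \eqref{eq:interp} is the formula of \cite[Theorem II]{HT93} with the index $[\cO_K^\times:\cO_F^\times]$ omitted, up to a unit constant and the value of $\psi$ at a fixed group element. Indeed, if $\delta$ generates the different of $K_\Sigma$, the ratio of Katz's periods is $\Nm(\delta)\Omega$ up to a unit, and changing the additive character by $\delta$ produces the factor $D_F^{-1/2}$. So if $S$ is minimal for $\chi$ and $\eta$ is the tautological character of $\Gamma_\infty$, then
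\[
\Katz\doteq[\cO_K^\times:\cO_F^\times]\,\theta_{K,S}(\chi^{-1}\eta),\qquad L^\alg_{p,\chi}\doteq\theta^\alg_{K,S}(\chi^{-1}\eta^{-1}).
\]
The second formula is the definition in \cite{BS}, and we take it as the definition for all $\chi$. Below, $\theta^?$ denotes either $\theta$ or $\theta^\alg$.

\begin{lemma}\label{lem:formal}
Let $\psi$ be any character of $G_{k,S}$, with values in a complete local ring.
\begin{enumerate}
\item[i)] For $v\notin S\cup\Sigma$, we have $\theta^?_{k,S\cup\{v\}}(\psi)\doteq(1-\psi(v))\,\theta^?_{k,S}(\psi)$.
\item[ii)] If $k'/k$ is finite abelian and unramified outside $S\cup\Sigma$, then $\theta^?_{k',S}(\psi|_{k'})\doteq\prod_\xi\theta^?_{k,S}(\psi\xi)$, where $\xi$ runs over the characters of $\Gal(k'/k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\theta$, use \eqref{eq:interp}. The gamma factors are inductive up to a root of unity that is independent of $\lambda$ \cite[\S3]{Ta}. For $\theta^\alg$, use the localization triangle at $v$ and Shapiro's lemma.
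\end{proof}

Let $I\subset W[[G_{k,S}]]$ be the augmentation ideal, and $I_v$ the ideal generated by the $g-1$ with $g$ in the decomposition group at $v$.

\begin{theorem}\label{thm:cnf}
Let $v_0\in S$ be a prime of $k$.
\begin{enumerate}
\item[i)] $w\theta^?_{k,S}\in\prod_{v\in S\setminus\{v_0\}}I_v$.
\item[ii)] $w\theta_{k,S}\equiv u\,w\theta^\alg_{k,S}\pmod{I^{\#S}}$ for some $u\in W^\times$.
\end{enumerate}
\end{theorem}

\subsection{The Euler class}
Let $\widehat G=\fo\otimes\widehat{\mathbb G}_m$. Let $\delta$ generate the different of $k_\Sigma$, and put $x_\sigma=\sigma(x/\delta)$. A function on $\widehat G$ has the form $f=\int_\fo\exp(\sum x_\sigma t_\sigma)\,\mu_f(x)$ for a measure $\mu_f$. A basis $(e_i)$ of $\fo$ determines an invariant volume form $\omega$, and $dt:=\bigwedge dt_\sigma=\nu\omega$ with $\nu=\det(\sigma(e_i))$. The numbers $\nu^2$, $\Nm(\delta)$ and $|\delta|^{-1}$ agree up to $\ZZ_p^\times$. Groups act by pull-back, and the map
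\[
\Omega^d(\widehat G)\longrightarrow M:=W[[U]],\qquad f\omega\longmapsto\Nm(x)^{-1}\mu_f|_U
\]
is $U$-equivariant. The fundamental class of the zero section of ${\rm Spec}\,\cO(\widehat G)$ gives morphisms
\[
\ZZ[-d]\to\RG_{\{0\}}(\Omega^d)\to\Omega^d(\widehat G)\to M,
\]
and hence a class $\Eu\in H^d(\cO_{k,S}^\times,M)$. Let $\Eu_0\in H^d(\Delta,W)=\Hom(\bigwedge^d\Delta,W)$ be its total mass.

\begin{lemma}\label{lem:euler}
$\Eu_0\doteq\vol(U)\cdot\det(\log)$, where $\vol(\fo)=1$ and the determinant of $\log:\Delta\to k_\Sigma$ is taken in the basis $(e_i)$.
\end{lemma}
\begin{proof}
Let $\mathcal B$ be the Tate algebra over $\CC_p$ of the closed polydisc of radius $r<1$ in $\widehat G$. It is $U$-stable, and the $t_\sigma$ form a regular sequence in it which cuts out a reduced finite set of torsion points. Choose $\epsilon\in\mathcal B$ equal to $1$ at the origin and to $0$ at the other points of this set. The Koszul complex $\mathcal K^i=\bigoplus_{\#J=i}\mathcal B\,dt/\prod_{\sigma\in J}t_\sigma$ maps equivariantly to the \v Cech complex that computes local cohomology. So over $\mathcal B$ the class of the zero section is the composite
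\[
\CC_p[-d]\xrightarrow{\ \epsilon\ }H^d(\mathcal K)[-d]\simeq\mathcal K\longrightarrow\mathcal K^0 .
\]

Inside the locally analytic de Rham complex of $U$, consider
\[
\mathcal P=\bigotimes_\sigma\big[\,\CC_p\oplus\CC_p\log x_\sigma\longrightarrow\CC_p\,dx_\sigma/x_\sigma\,\big].
\]
This is a resolution of $\CC_p$. Its last term is the trivial representation, and its extension class is $\pm\bigcup_\sigma\log\sigma=\pm\nu\det(\log)$.

Mahler coefficients of locally analytic functions decay exponentially. So for $r$ close to $1$, the pairing $\langle f,g\rangle=\int_Ug\,\mu_f$ extends to $f\in\mathcal B$, for the coefficients $g$ of forms in $\mathcal P$. Multiplication by $t_\sigma$ is adjoint to $\partial/\partial x_\sigma$. Pairing $f\,dt/\prod_{\sigma\in J}t_\sigma$ with $g\bigwedge_{\sigma\notin J}dx_\sigma$ by $\pm\langle f,g\rangle$ therefore defines an equivariant morphism $\mathcal K\to\mathcal P^\vee[-d]$. In degree $d$ it sends $\epsilon$ to $\pm\langle\epsilon,1\rangle=\pm\vol(U)$, as one sees from the Fourier expansion of the characteristic function of $U$. In degree $0$ it is $\pm\Nm(\delta)/\nu$ times the total mass. Hence $\Eu_0=\pm\nu^2\Nm(\delta)^{-1}\vol(U)\det(\log)$.
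\end{proof}

\subsection{The Eisenstein class}
Let $\fa$ be a fractional ideal of $k$ prime to $S\cup\Sigma$. Put $\widetilde A=\varprojlim_{\mathfrak n}\fa\mathfrak n\otimes_{\cO_K}A$, where $\mathfrak n$ runs over the ideals supported on $S$. The transition maps are \'etale, the formal group is $\widehat G$, and $\cO_{k,S}^\times$ acts on $\widetilde A$. Let $\cC$ be the group of locally constant, compactly supported functions $k_S\to\ZZ$, and $\cC_0$ the kernel of evaluation at $0$. An element of $\cC$ defines a cycle on $\widetilde A$, pulled back from a sum of \'etale torsion sections at finite level.

Let $H=\widehat G[p]\cong\mu_p^d$ and $B=\widetilde A/H$. The direct image of $\Omega^d$ on $B$ decomposes under the characters of $H$. Let $\cF$ be the sum of the non-trivial components. At each finite level, $\cF$ is a sum of line bundles which are algebraically trivial and non-trivial on every fibre. Thus $\RG(B,\cF)=0$. For the support $Z$ of a cycle, this gives
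\[
\RG(B\setminus Z,\cF)\simeq H^d_Z(B,\cF)[1-d].
\]
Take the direct limit over all $Z$, and over those $Z$ which miss the origin, using Godement resolutions to keep the group action. Then restrict to the spectrum $\widehat B$ of the completed local ring of $B$ at the origin. Cycle classes give a morphism of equivariant triangles
\[
\big(\cC_0\to\cC\to\ZZ\big)[1-d]\longrightarrow\big(\cF(\widehat B)\to\RG(\widehat B\setminus\{0\},\cF)\to H^d_{\{0\}}(\cF)[1-d]\big),
\]
whose last component is the class of the zero section. Compose the first component with $\cF(\widehat B)\to M$. As $\cC_0$ is free, we obtain a class $\Eis\in H^{d-1}(\cO_{k,S}^\times,\Hom(\cC_0,M))$ such that
\begin{equation}\label{eq:boundary}
\partial\Eis=\pm\Eu,
\end{equation}
where $\partial$ is the connecting map attached to $0\to\cC_0\to\cC\to\ZZ\to0$.

Let $R$ be an Artinian quotient of $W[[G_{k,S}]]$ and $\psi$ the resulting character. Let $g\in k_v^\times$ act on $R$-valued functions on $k_v$ by $(gf)(x)=\psi_v(g)f(gx)$. Then
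\[
b_v(g)=\psi_v^{-1}\cdot\big(1_{g^{-1}\cO_v}-1_{\cO_v}\big)
\]
is a cocycle whose values have compact support in $k_v^\times$. Since $\psi_\Sigma\psi_S$ is trivial on $\cO_{k,S}^\times$, we may define
\begin{equation}\label{eq:def}
w\,\theta_\fa(\psi)=\int_U\psi_\Sigma\ \Big(\Eis\cup\bigcup_{v\in S}b_v\Big)\cap[\Delta].
\end{equation}
The factor $w$ is understood as follows. The group $\mu$ acts freely on $U$, so $\Hom(\cC_0,M)$ is coinduced for $\mu$, and $\Eis$ is a class of $\Delta$ with values in $\Hom_\mu(\cC_0,M)$. The measures integrated in \eqref{eq:def} are then $\mu$-invariant after multiplication by $\psi_\Sigma$, and $\theta_\fa(\psi)$ is the integral over $U/\mu$. As $R$ varies, this defines $\theta_\fa\in W[[G_{k,S}]]$. Put $\theta'=\sum[\fa]^{-1}\theta_\fa$, the sum being over the $h_S$ classes in the $S$-class group.

\subsection{Proof of Proposition~\ref{prop:interp}}\label{ss:interp}
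Let $\psi$ have weight $j$, and put $\Delta_0=\Delta\cap\cO_k^\times$. The class $\bigcup b_v$ is $\psi_S^{-1}$ times the pull-back of a generator of $H^{\#S}(\ZZ^S,\ZZ[\ZZ^S])$. Its cap product with $[\Delta]$ is therefore $\pm\sum_x[\Delta_0]\otimes\phi_x$. Here $x$ runs over $k_S^\times/\Delta\prod_{v\in S}\cO_v^\times$, and $\phi_x$ is the restriction of $\psi_S^{-1}$ to $x\prod\cO_v^\times$.

On $U$ we have $\psi_\Sigma=\varepsilon\Nm^j$ with $\varepsilon=\lambda_\Sigma|_U$. Extend $\varepsilon$ by zero and write it as $\sum_{y\in k_\Sigma/\fo}\widehat\varepsilon(y)\,\mathbf e({\rm Tr}(\,\cdot\,y/\delta))$. Put $\partial_z=\prod\partial/\partial z_\sigma$. The integral of $\psi_\Sigma$ against the image in $M$ of a form $g\,dz$ is
\begin{equation}\label{eq:functional}
\nu\,\Nm(\delta)^{j-1}\,\Omega^{j[k:K]}\sum_y\widehat\varepsilon(y)\,(\partial_z^{j-1}g)(y).
\end{equation}
We may compute this on a complex torus $\CC^d/\fa\mathfrak n$, after replacing $\Delta_0$ by a subgroup of finite index and dividing by the index. We need the value at the origin of the unique equivariant class of degree $d-1$ which has average zero under $H$, and whose polar part is $\partial_z^{j-1}$ of the cycle
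\[
\Phi(\alpha)=\phi_x(\alpha)\,\widehat\varepsilon(-\alpha),\qquad\alpha\in\fa\,\cO_{k,S\cup\Sigma}.
\]
Note that $\Phi$ has average zero under $H$, because $\varepsilon$ is supported on $U$.

We represent this class by a Poincar\'e series; compare \cite[\S3]{KS}. The group $\Delta_0$ acts freely and cocompactly on $\mathcal X=\mathbb R_{>0}^d/\mathbb R_{>0}$, with $u$ acting by $|\sigma(u)|^{-2}$. On $(\CC^d\setminus0)\times\mathcal X$, put $s_i=r_i\bar z_i/\sum r_l|z_l|^2$ and $\mathrm d=\bar\partial+d_{\mathcal X}$, and let
\[
\beta=(d-1)!\sum_i(-1)^{i-1}s_i\bigwedge_{l\neq i}\mathrm ds_l\otimes dz.
\]
This form is invariant, and it is closed because $\sum z_i\,\mathrm ds_i=0$. For fixed $r$ it is the Bochner--Martinelli representative of $\pm dz/\prod z_i$. The series $\sum_\alpha\Phi(\alpha)(\partial_z^{j-1}\beta)(z-\alpha)$ converges absolutely since $j\geq3$, so it represents our class up to sign. The component of $\partial_z^{j-1}\beta$ of top degree in $r$ is
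\[
\pm(jd-1)!\,\frac{\prod(r_i\bar z_i)^j}{(\sum r_i|z_i|^2)^{jd}}\,d^\times r\otimes dz .
\]
By Dirichlet's integral, its integral over $\mathcal X$ is $\pm\Gamma(j)^d\prod z_i^{-j}\,dz$. Unfolding, the sum in \eqref{eq:functional} contributes $\pm\Gamma(j)^d\sum_{\alpha\bmod\Delta_0}\Phi(\alpha)\Nm(\alpha)^{-j}$.

Now $\Nm(\alpha)^{-j}$ is the product of the $\lambda_v(\alpha)$ over all finite $v$. Summing over $x$ and $\fa$ turns the last sum into
\[
w\,L^{S\cup\Sigma}(\lambda,0)\sum_{y\in k_\Sigma^\times/U}\lambda_\Sigma(y)\,\widehat\varepsilon(-y).
\]
By Tate's local functional equation, the sum over $y$ equals $\lambda_\Sigma(\delta)|\delta|^{-1/2}\prod_{v\in\Sigma}\gamma(1,\lambda_v^{-1})$. Hence $\theta'(\psi)$ is the right side of \eqref{eq:interp} multiplied by $u_0\,\psi_\Sigma(\delta)$, where $u_0=\pm\nu|\delta|^{-1/2}/\Nm(\delta)$. Since $u_0^2\in\ZZ_p^\times$, we have $u_0\in W^\times$. We take $\theta_{k,S}=u_0^{-1}[\rec\delta]^{-1}\theta'$. \qed

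\subsection{Proof of Theorem~\ref{thm:cnf}}
Put $J=\prod_{v\neq v_0}I_v$, and work in an Artinian quotient. For $v\neq v_0$, replace $b_v$ in \eqref{eq:def} by the cohomologous cocycle
\[
b_v(g)-(g-1)1_{\cO_v}=(\psi_v^{-1}-1)\big(1_{g^{-1}\cO_v}-1_{\cO_v}\big)-(\psi_v(g)-1)1_{g^{-1}\cO_v}.
\]
This is allowed because the factor $b_{v_0}$ keeps the product inside $\cC_0\otimes R$. The new cocycle takes values in $I_v$, which proves i) for $\theta$. Its value at the origin is $1-\psi_v(g)$. Modulo $I$, the cocycle $b_{v_0}$ is the coboundary of $1_{\cO_{v_0}}$. So, modulo $IJ$, the cup product is the image of $\bigcup_{v\neq v_0}(1-\psi_v)$ under the connecting map of $0\to\cC_0\to\cC\to\ZZ\to0$. By \eqref{eq:boundary},
\begin{equation}\label{eq:analytic}
w\theta'\equiv\pm h_S\Big(\Eu_0\cup\bigcup_{v\neq v_0}(\rec_v-1)\Big)\cap[\Delta]\pmod{I^{\#S}}.
\end{equation}

By global duality, $H^2$ of the Selmer complex surjects onto the sum of the local $H^2$ at the primes $v\in S\setminus\{v_0\}$. These are cyclic with annihilators $I_v$, so i) holds for $\theta^\alg$.

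At the trivial character, $H^1$ of the Selmer complex is the kernel of $\cO_{k,S}^\times\otimes\ZZ_p\to U_p$, where $U_p$ is the pro-$p$ part of $U$. There is an exact sequence $0\to\mathfrak X\to H^2\to\ZZ_p^{S\setminus\{v_0\}}\to0$, in which $\mathfrak X$ is an extension of the $p$-part of the $S$-class group by the cokernel of that map. Put $\Delta_p=\Delta\otimes\ZZ_p$. If $\log\Delta_p$ has rank less than $d$, then $\Eu_0=0$ and $\mathfrak X$ is infinite, so both sides of ii) lie in $I^{\#S}$.

Otherwise $\Delta_1=\ker(\log|\Delta_p)$ has rank $\#S-1$. Let $\rho$ be the determinant of $(\rec_v-1)_{v\neq v_0}$ on a basis of $\Delta_1$, and let $t$ be the order of the torsion of $U_p$. The logarithm preserves volume locally, so $\vol(U)\doteq t\vol(\log U)$. By \eqref{eq:analytic} and Lemma~\ref{lem:euler}, modulo $I^{\#S}$,
\[
w\theta_{k,S}\doteq h_S\,t\,[\log U:\log\Delta_p]\,\rho .
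\]
Next put the matrix of the Selmer complex in Smith normal form modulo $I$. Its determinant is congruent to a unit times $\#\mathfrak X$ times the determinant of the Bockstein map from $H^1$ to $I/I^2\otimes\ZZ_p^{S\setminus\{v_0\}}$. The components of that map are $\pm(\rec_v-1)$ \cite[\S\S11.2--11.3]{Ne}. Hence $\theta^\alg_{k,S}\doteq\#\mathfrak X\,[\Delta_1:H^1]\,\rho$ modulo $I^{\#S}$. Finally, the snake lemma applied to the torsion subgroups of $\cO_{k,S}^\times\otimes\ZZ_p$ and $U_p$ gives
\[
w\cdot\#\mathfrak X\,[\Delta_1:H^1]\doteq h_S\,t\,[\log U:\log\Delta_p].
\]
This proves ii). \qed

\section{Selmer groups at ultraprimes}\label{sec:ultra}
In this section we collect the Galois cohomology needed to choose auxiliary primes.

\subsection{Patching}
Fix a non-principal ultrafilter on $\mathbb N$. An \emph{ultraprime} is a sequence $q=(q_N)$ of primes, each with a chosen extension to $\overline K$, taken up to agreement for almost all $N$. Ordinary primes are the constant sequences.

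Let $\cS\supset\Sigma^c$ be a finite set of ultraprimes outside $\Sigma$. The cohomology of a finite Galois module, with ramification allowed in $\cS_N\cup\Sigma$, has order bounded independently of $N$. Its ultraproduct is the \emph{patched} cohomology. Passing to limits defines patched cohomology for lattices, for vector spaces over local fields, and for $\mu_{p^\infty}$. Exact sequences and duality theorems carry over \cite[\S2]{Sw}. All cohomology in this section is patched, and we keep the notation $\Hom(k_v^\times,-)$ for local $H^1$ with trivial coefficients.

Let $\cH_k(\cS)$ be the global $H^1$ with coefficients in $\ZZ_p$; it is free of finite rank. Let $\cW$ be the $p$-adic completion of the ultrapower of $W$, which is a complete discrete valuation ring. For a fixed character $\psi$ and $\ell_1,\dots,\ell_n\in\cH_k(\cS)$, the character $\psi\prod(1+X_i)^{\ell_i}$ comes from a sequence of Galois characters modulo each power of the maximal ideal. So we may define
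\[
\theta^?_{k,\cS}\Big(\psi\prod(1+X_i)^{\ell_i}\Big)
\]
as the ultralimit, a power series over $\cW$. The matrices of the Selmer complexes have bounded size, so they too have a limit, and it computes the patched groups. Lemma~\ref{lem:formal} and Theorem~\ref{thm:cnf} pass to the limit.

Let $L_\infty/K$ be an abelian extension containing $k(\mu_{p^\infty})$, and let $\mathcal G$ be the ultrapower of $G_{L_\infty}$. An ultraprime is \emph{split} in $L_\infty$ if almost all its terms split in each finite subextension. Let $E$ be a local field of characteristic $0$ or $p$, and let $\rho$ be an $E$-valued character of $\Gal(L_\infty/k)$. A class $x\in H^1(k,\rho)$ restricts to a homomorphism $\mathcal G\to E$. Write $x(r)$ for its value at the Frobenius of a split ultraprime $r$ at which it is unramified.

\begin{lemma}\label{lem:cheb}\leavevmode
\begin{enumerate}
\item[i)] If $\rho\neq\one$, restriction to $\mathcal G$ is injective. Non-zero restrictions of classes over $k$ that belong to distinct characters $\rho$ are linearly independent.
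\item[ii)] Given finitely many classes $x_i$ and $g\in\mathcal G$, there is a new split ultraprime $r$ of degree one with $x_i(r)=x_i(g)$ for all $i$.
\item[iii)] If $E$ has characteristic $0$, the vectors $(x_i(r))_i$ are Zariski dense in the $E$-span of the vectors $(x_i(g))_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
The kernel of restriction comes from $H^1(L_\infty/k,\rho)$, which is killed by every $\rho(g)-1$. The restriction of a class in $H^1(k,\rho)$ is a $\rho$-eigenvector for conjugation. This gives i). For ii), apply Chebotarev's theorem at each level $N$, with precision tending to infinity. For iii), note that in characteristic zero an additive subgroup is Zariski dense in its span.
\end{proof}

\begin{lemma}\label{lem:free}
There is a finite set $T$ of new ultraprimes, with $\ell_0(t)\neq0$ for $t\in T$, such that
\[
\cH_k(\cS\cup T)\longrightarrow\bigoplus_{v\in\cS\cup\Sigma}\Hom(k_v^\times,\ZZ_p)
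\]
is surjective. If $k=K$ and a given character $\psi$ is non-trivial on $G_{K(\mu_{p^\infty})}$, we may also require $\psi(t)\neq1$.
\end{lemma}
\begin{proof}
By Poitou--Tate duality, it is enough that every non-zero class of $H^1(k,\mu_{p^\infty})$ unramified outside $\cS\cup\Sigma$ be non-trivial at some $t$. Only the finitely many classes $x$ of order $p$ need be considered. Since $H^1(k(\mu_{p^\infty})/k,\mu_{p^\infty})=0$, each $x$ is non-zero on the ultrapower of $G_{k(\mu_{p^\infty})}$. A group is not the union of two proper subgroups, so some $g$ in it has $x(g)\neq0$ and $\psi(g)\neq1$. These conditions persist on a coset of a subgroup of finite index, on which $\ell_0$ is not identically zero. Now apply Chebotarev's theorem.
\end{proof}

\subsection{Selmer groups and determinants}
Let $\psi$ be an $E$-valued character, unramified outside $\cS\cup\Sigma$, such that $\psi\cyc$ is non-trivial at each prime of $\Sigma$.

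\begin{definition}
Let $\cS(\psi)$ be the set of $v\in\cS$ with $\psi_v=\one$; if $\psi=\one$, we delete from it one fixed prime $v_0\in\Sigma^c$ of $k$. Let $\cU\subset H^1(k,\psi(1))$ be $H^1$ of the Selmer complex. It consists of the classes unramified outside $\cS\cup\Sigma$ and trivial at $\Sigma$. For non-zero $\ell_v\in\Hom(k_v^\times,E)$, $v\in\cS(\psi)$, put
\[
\Sel=\{u\in\cU:\ell_v(u)=0\text{ for all }v\in\cS(\psi)\}.
\]
Let $\Sel^*\subset H^1(k,\psi^{-1})$ consist of the classes which are unramified outside $\cS\cup\Sigma$, lie in $E\ell_v$ at $v\in\cS(\psi)$, and are trivial at the rest of $\cS$.

Put $n=\#\cS(\psi)$. If $\cU$ has a basis $u_1,\dots,u_n$, let $D(\psi)$ be the multilinear form $\det(\ell_v(u_i))$. Otherwise put $D(\psi)=0$.
\end{definition}

Adding a prime to $\cS$ changes neither group, provided that we impose the condition $\ord_v$ when $\psi_v=\one$.

\begin{lemma}\label{lem:det}\leavevmode
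\begin{enumerate}
\item[i)] $\dim\Sel=\dim\Sel^*$, and these groups vanish if and only if $D(\psi)((\ell_v))\neq0$.
\item[ii)] There is $C\in E^\times$ such that, for all $\ell\in\cH_k(\cS)$,
\[
\theta^\alg_{k,\cS}(\psi(1+Y)^\ell)\equiv C\,D(\psi)((\ell_v))\,Y^n\pmod{Y^{n+1}}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Sel_0^*$ be the subgroup of classes trivial on all of $\cS$. Duality gives exact sequences
\[
0\to\Sel_0^{*\vee}\to H^2\to E^n\to0,\qquad0\to\Sel\to\cU\to E^n\to\Sel^{*\vee}\to\Sel_0^{*\vee}\to0 .
\]
As $\dim H^2=\dim\cU$, we get $\dim\cU\geq n$ and i). At $Y=0$ the matrix of the Selmer complex has corank $\dim\cU$. If this exceeds $n$, then ii) is clear. If it equals $n$, the coefficient of $Y^n$ is a non-zero constant times the determinant of the Bockstein map $\cU\to H^2=E^n$, whose components are $\pm\ell_v$.
\end{proof}

Suppose that $\psi$ is trivial on $G_{L_\infty}$, and let $r$ denote a new split ultraprime. The group $\Hom(k_r^\times,\ZZ_p)$ has a basis $\ord_r,\tau_r$, where the tame character $\tau_r$ is normalized by $\tau_r(u)=u(r)$ for $u$ unramified at $r$.

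\begin{lemma}\label{lem:move}\leavevmode
\begin{enumerate}
\item[i)] Let $u\in\Sel$ and $\kappa\in\Sel^*$. If $u(r)\kappa(r)\neq0$, then adding $r$ with the condition $\tau_r$ lowers $\dim\Sel$.
\item[ii)] Add $r_1,\dots,r_s$ with the conditions $\ord_{r_i}+y\tau_{r_i}$. For all but finitely many $y$, this does not raise $\dim\Sel$, and it lowers it if $\sum u(r_i)\kappa(r_i)\neq0$.
\item[iii)] Suppose that $\Sel=0$. Let $q\in\cS(\psi)$ and let $\ell_q^1$ be independent of $\ell_q$. There are non-zero classes $u_q\in\cU$ and $\kappa_q\in H^1(k,\psi^{-1})$ with the following property. For any $r$, replace $\ell_q$ by $\ell_q+x\ell_q^1$ and add $r$ with the condition $\ord_r+y\tau_r$. Then
\[
\frac{\partial^2}{\partial x\,\partial y}\log D(\psi)\Big|_{x=y=0}=u_q(r)\,\kappa_q(r).
\]
Moreover $\ell_q(u_q)=1$, and $\kappa_q$ satisfies the conditions of $\Sel^*$ away from $q$.
\end{enumerate}
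\end{lemma}
\begin{proof}
i) If $u'$ lies in the new Selmer group, reciprocity with $\kappa$ gives $\ord_r(u')\kappa(r)=0$. So the new group is $\{u'\in\Sel:u'(r)=0\}$.

ii) The new group is the kernel of a matrix depending linearly on $y$, and at $y=0$ it is $\Sel$. This gives the first claim. If the generic dimension does not drop, then $u$ deforms to an element $u+yu_1$ of the kernel modulo $y^2$. Then $\ord_{r_i}(u_1)=-u(r_i)$, and reciprocity between $u_1$ and $\kappa$ gives $\sum u(r_i)\kappa(r_i)=0$.

iii) After adding $r$ with the condition $\ord_r$, let $(u_v)$ be the basis of $\cU$ dual to the conditions. The class $u_q$ does not depend on $r$. By duality there is a class $\kappa_q$ which satisfies the conditions of $\Sel^*$ away from $q$, and is congruent to $\ell_q^1$ modulo $E\ell_q$ at $q$. Up to a constant,
\[
D(\psi)=\big(1+x\ell_q^1(u_q)\big)\big(1+y\tau_r(u_r)\big)-xy\,\ell_q^1(u_r)\,\tau_r(u_q).
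\]
Here $\tau_r(u_q)=u_q(r)$, and reciprocity between $u_r$ and $\kappa_q$ gives $\ell_q^1(u_r)=-\kappa_q(r)$.
\end{proof}

\section{The main conjecture up to a twist}\label{sec:twist}
The objective of this section is Theorem~\ref{thm:twisted}. Let $\mathbf C$ be an algebraic closure of ${\rm Frac}(\cW)$. Its elements of absolute value one will be called units.

\subsection{Tame derivatives}
Let $L/K$ be finite abelian and put $L_\infty=LK_0(\mu_{p^\infty})$. Let $S\supset\Sigma^c$ be a finite set of ultraprimes with $\ell_0(v)\neq0$ for all $v\in S$, such that $L/K$ is unramified outside $S\cup\Sigma$. Let $V$ be a finite set of ultraprimes split in $L_\infty$.

Take $K\subset k\subset L$ and a character $\chi$ of $\Gal(L/k)$. Put $s=\#S(\chi)$, and let $n$ be the number of primes of $k$ above $V$. For $\ell\in\cH_k(S\cup V)$, Theorem~\ref{thm:cnf} i) gives
\begin{equation}\label{eq:order}
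\theta^?_{k,S\cup V}\big(\chi(1+X)^{\ell_0}(1+Y)^\ell\big)\in Y^n(X,Y)^s\,\mathbf C[[X,Y]].
\end{equation}
(If $\chi\neq\one$, first add a prime $v_0$ with $\chi(v_0)\neq1$; its Euler factor is invertible.)

\begin{definition}
Let $Z^?_k(\chi)(\ell)$ be the coefficient of $X^sY^n$ in \eqref{eq:order}. It is a homogeneous polynomial of degree $n$ on $\cH_k(S\cup V)$. Let $P_k(\chi)$ be the multilinear form in $(\ell_q)_{q\in V}$ obtained from $D(\chi)$ by setting $\ell_v=\ord_v$ for $v\in S(\chi)$.
\end{definition}

\begin{lemma}\label{lem:Z}\leavevmode
\begin{enumerate}
\item[i)] For $k\subset k'\subset L$, the restriction of $Z^?_{k'}(\chi|_{k'})$ to $\cH_k(S\cup V)$ is a unit times $\prod_\xi Z^?_k(\chi\xi)$, where $\xi$ runs over the characters of $\Gal(k'/k)$.
\item[ii)] $Z_k(\one)\doteq Z_k^\alg(\one)$.
\item[iii)] $Z_k^\alg(\chi)$ is a non-zero constant times the pull-back of $P_k(\chi)$.
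\item[iv)] Let $k=K$. Enlarging $S$ or $V$ by one prime multiplies $Z^?_K(\chi)$, on the original space and up to a unit, by the following factor: $\ell(q)$ for a new $q\in V$; $\ell_0(v)$ for a new $v\in S$ with $\chi(v)=1$; and $1-\chi(v)$ for any other new $v\in S$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:order}, these coefficients are multiplicative, so i) and iv) follow from Lemma~\ref{lem:formal}. Part ii) follows from Theorem~\ref{thm:cnf} ii), since $s+n$ is one less than the number of primes above $S\cup V$. For iii), apply Lemma~\ref{lem:det} ii) to $X\ell_0+Y\ell$. The character $\ell_0$ restricts to $\ell_0(v)\ord_v$ at $v\in S$ and to $0$ at $V$.
\end{proof}

\begin{lemma}\label{lem:good}
One can enlarge $V$ so that every $P_k(\chi)$ is irreducible over $\mathbf C$, and the forms $P_K(\chi)$ are pairwise non-proportional.
\end{lemma}
\begin{proof}
The non-zero classes used below restrict non-trivially to $\mathcal G$. By Lemma~\ref{lem:cheb} i), only the classes $\kappa$ for $\chi=\one$ need comment. If such a class dies on $\mathcal G$, it is a combination of $\ell_0$ and $\log\cyc$. It is trivial at $v_0$, where $\log\cyc$ is ramified and $\ell_0$ is unramified and non-zero. So it vanishes.

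By Lemmas~\ref{lem:cheb} and \ref{lem:move} i), we can enlarge $V$ until it is non-empty and all the $P_k(\chi)$ are non-zero. For each $k$, fix a $\QQ_p$-rational point $(\ell_q)$ at which none of the $P_k(\chi)$ vanishes, and fix the $\ell_q^1$. Lemma~\ref{lem:move} iii) gives classes $u_q^\chi$ and $\kappa_q^\chi$. By Lemma~\ref{lem:cheb}, there is one more split ultraprime $r$ such that:
\begin{enumerate}
\item[a)] $u_q^\chi(r')\kappa_q^\chi(r')\neq0$ for all $k$, all $\chi$, and all primes $q$ above $V$ and $r'$ above $r$ in $k$;
\item[b)] for $k=K$ and one fixed $q\in V$, the numbers $u_q^\chi(r)\kappa_q^\chi(r)$ are pairwise distinct.
\end{enumerate}
For b), note that the four classes attached to $\chi\neq\chi'$ belong to the distinct characters $\chi\cyc$, $\chi'\cyc$, $\chi^{-1}$, $\chi'^{-1}$.

Add $r$ to $V$. A factorization of a multilinear form partitions its blocks of variables into two sets, and the mixed derivatives of its logarithm between the two sets vanish. By a) and Lemma~\ref{lem:move} iii), no such partition exists. By b), the forms $P_K(\chi)$ have different logarithmic derivatives.
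\end{proof}

\begin{proposition}\label{prop:a}
There is $a\in\widehat\ZZ^\times$ with the following property. Let $\chi$ be a character of $K$ of finite order, let $S$ be as above for the field cut out by $\chi$, and let $V$ be split in $K^{\rm ab}$. Then, as $\xi$ runs over the generators of $\langle\chi\rangle$,
\[
Z_K(\xi)=c_\xi\,Z_K^\alg(\xi^a)
\]
for constants $c_\xi\in\mathbf C^\times$ whose product is a unit.
\end{proposition}
\begin{proof}
Each triple $(\chi,S,V)$ imposes a closed condition on $a$. By compactness, it suffices to treat finitely many triples. Let $B_0$ be the group generated by their characters, and $m$ its exponent. Choose a character $\chi_0$ of order $m$ with $\langle\chi_0\rangle\cap B_0=1$, and let $L$ be cut out by $B_0$ and $\chi_0$.

Take the unions of the sets $S$ and of the sets $V$, and add the primes outside $\Sigma$ that ramify in $L$. Enlarge $V$ as in Lemma~\ref{lem:good}. Then enlarge $S$ by Lemma~\ref{lem:free}, so that $\cH_k(S\cup V)$ surjects onto $\bigoplus_{q\in V}\Hom(k_q^\times,\ZZ_p)$ for every $k\subset L$. This does not change the $P_k(\chi)$. By Lemma~\ref{lem:Z} iii), the $Z_k^\alg(\chi)$ are now irreducible, and pairwise non-proportional for $k=K$.

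By Lemma~\ref{lem:Z} i) and ii), we have $\prod_{\xi\in B}Z_k(\xi)\doteq\prod_{\xi\in B}Z_k^\alg(\xi)\neq0$ for every group $B$ of characters of $\Gal(L/k)$. M\"obius inversion gives the same identity for the product over the generators of a cyclic group. All the factors have the same degree. By unique factorization, each $Z_k(\chi)$ is proportional to $Z_k^\alg(\chi^b)$ for some generator $\chi^b$ of $\langle\chi\rangle$. For $k=K$ we obtain a permutation $\pi$ of the characters which preserves the set of generators of each cyclic subgroup, and relations
\[
Z_K(\chi)=c_\chi Z_K^\alg(\pi\chi).
\]
The product of the constants over each such set of generators is a unit.

We claim that $\pi$ is a power map on $B_0$. Let $B$ be the character group of $\Gal(k/K)$. Restrict the proportionality between $Z_k(\chi|_k)$ and $Z^\alg_k(\chi^b|_k)$ to $\cH_K(S\cup V)$. By Lemma~\ref{lem:Z} i) and unique factorization, $\pi(\chi B)=\chi^bB$. Hence $\pi(\chi)/\pi(\chi')\in\langle\chi/\chi'\rangle$ for all $\chi$ and $\chi'$. Write $\pi(\chi_0)=\chi_0^a$. For $\chi\in B_0$ we have $\chi_0^a/\pi(\chi)=(\chi_0/\chi)^i$ for some $i$. Since $\pi(\chi)\in B_0$, this forces $i\equiv a\pmod m$ and $\pi(\chi)=\chi^a$.

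Finally, return to each original pair $(S,V)$ by Lemma~\ref{lem:Z} iv), removing the extra primes of $V$ first. The linear forms $\ell(q)$ to be cancelled are non-zero by the surjectivity above. The ratios $(1-\chi^a(v))/(1-\chi(v))$ are units.
\end{proof}

\subsection{Descent to the Iwasawa algebra}
We fix $a$ as in Proposition~\ref{prop:a}.

\begin{theorem}\label{thm:twisted}
For every finite set $S\supset\Sigma^c$ of primes outside $\Sigma$, we have $\theta_{K,S}\doteq\theta^\alg_{K,S}(\Psi^a)$.
\end{theorem}
\begin{proof}
We use induction on $\#S$. Let $G$ be a ray class group modulo $\mathfrak fp^\infty$, with $\mathfrak f$ supported on $S$. It is the product of $\Gamma_\infty$ and a finite group, and $R=\ZZ_p[[G]]$ is reduced and Cohen--Macaulay. Write $\theta$ and $\vartheta\in R$ for the images of the two sides. The characters of finite order that are non-trivial at finitely many given ultraprimes with $\ell_0(v)\neq0$ are Zariski dense. Since $\theta$ is not a zero-divisor, Proposition~\ref{prop:a} with $V=\emptyset$ shows that $\vartheta$ is not one either.

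\emph{Step 1: a relation.} Let $V$ be split in $K^{\rm ab}$, and let $T$ be as in Lemma~\ref{lem:free} for $\cS=S\cup V$. For $\ell\in\cH_K(S\cup T\cup V)$, let $z(\ell)\in\cW[[G]]$ and $z^\alg(\ell)\in R$ be the coefficients of $Y^{\#V}$ in
\[
\theta_{K,S\cup T\cup V}(\Psi(1+Y)^\ell)\qquad\text{and}\qquad\theta^\alg_{K,S\cup T\cup V}(\Psi^a(1+Y)^\ell).
\]
By Proposition~\ref{prop:a}, the identity $z(\ell)z^\alg(\ell')=z(\ell')z^\alg(\ell)$ holds at a dense set of characters, and so it holds in $\cW[[G]]$. Choose $\ell'$ with $\ell'_q=\ord_q$ for all $q\in V$. By Lemma~\ref{lem:formal} i),
\[
z(\ell')\doteq\theta\prod_{t\in T}(1-\Psi(t)),\qquad z^\alg(\ell')\doteq\vartheta\prod_{t\in T}(1-\Psi(t)^a).
\]
The two products are associates and are not zero-divisors. Hence $z^\alg(\ell)$ belongs to the ideal
\[
\mathfrak j=\{x\in R:x\theta\in\vartheta\,\cW[[G]]\}.
\]

\emph{Step 2: $\mathfrak j$ lies in no prime $\fP$ of height one.} Suppose first that $\Psi$ is trivial modulo $\fP$ on the decomposition group of some $v\in S$ prime to $p$. That group has $\ZZ_p$-rank one, so $p\notin\fP$. The sum of the elements of the inertia group of $v$ in $G$ is then outside $\fP$. It lies in $\mathfrak j$ by the induction hypothesis and Lemma~\ref{lem:formal} i).

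Suppose now that there is no such $v$. The decomposition groups above $p$ have rank at least two in $G$. So does the image of $G_{K(\mu_{p^\infty})}$, because $F\neq\QQ$. Primes of dimension one are dense in ${\rm Spec}\,R/\fP$. We may therefore choose a homomorphism from $R/\fP$ to a local field, possibly of characteristic $p$, under which $\Psi^a$ becomes a character $\psi$ with the following properties: $\psi$ is non-trivial on $G_{K(\mu_{p^\infty})}$ and at each prime of $S$, and $\psi\cyc$ is non-trivial at each prime of $\Sigma$.

Apply Lemmas~\ref{lem:cheb} and \ref{lem:move} i) repeatedly, with $L_\infty=K^{\rm ab}$. At each stage, only two non-zero homomorphisms must be made non-zero at once, which is possible in any characteristic. We obtain a set $V$ such that $\Sel=0$ for the conditions $(\tau_q)_{q\in V}$. Choose $T$ with $\psi(t)\neq1$ for $t\in T$, and $\ell$ with $\ell_q=\tau_q$ for $q\in V$. By Lemma~\ref{lem:det}, $z^\alg(\ell)\notin\fP$.

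\emph{Step 3: conclusion.} By Step 2, there is $x\in\mathfrak j$ which is not a zero-divisor modulo $\vartheta$. This remains true in the flat $R$-algebra $\cW[[G]]$, so $\vartheta$ divides $\theta$ there. By faithful flatness, $\theta=b\vartheta$ with $b\in W[[G]]$.

Let $\chi$ be a character of the finite factor of $G$. The product of the branches of $\vartheta$ at the generators of $\langle\chi\rangle$ is a non-zero element of $\ZZ_p[[\Gamma_\infty]]$. Choose a character $\eta$ of $\Gamma_\infty$ of finite order at which it does not vanish. Then $\vartheta(\xi)\neq0$ for every generator $\xi$ of $\langle\chi\eta\rangle$. By Proposition~\ref{prop:a} with $V=\emptyset$, the product of the $b(\xi)$ is a unit. Each factor is integral, so $b(\chi\eta)$ is a unit. As $\chi$ was arbitrary, $b$ is a unit.
\end{proof}

\section{Removing the twist}\label{sec:remove}
In this section we show that $a=1$ and deduce the theorems of the introduction. A character is \emph{anticyclotomic} if it has the form $\phi^c/\phi$.

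\subsection{Congruences with CM families}
Let $\phi_0$ be a character of the torsion subgroup of the ray class group modulo $\mathfrak Cp^\infty$, with prime-to-$p$ conductor $\mathfrak C$. The theta series of its twists $\phi$ by characters of $\Gamma_\infty$ form a primitive nearly ordinary family of Hilbert modular forms, of tame level $D_{K/F}N_{K/F}\mathfrak C$, over an Iwasawa algebra $\Lambda$. We label the family so that the member $\phi$ has Galois representation $\Ind_K^F\phi$, with ordinary line $\phi_v$ at $v\in\Sigma$. At classical points, $\phi^c/\phi$ then lies in the range of interpolation of Katz.

\begin{theorem}[{\cite[Theorem I]{HT93}}]\label{thm:HT}
The function which sends $\phi$ to the value of the primitive Katz $p$-adic $L$-function at $\phi^c/\phi$ divides, after inverting $p$, the characteristic power series of the congruence module of this family.
\end{theorem}

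The next lemma is the tangent space form of the argument in \cite{HT94}.

\begin{lemma}\label{lem:ribet}
Let $\psi_1\neq\one$ be an anticyclotomic character of $G_{K,S}$ of finite order. Let $\psi=\psi_1\eta$, where $\eta$ is an anticyclotomic character of $\Gamma_\infty$ sufficiently close to $\one$. If $\theta_{K,S}(\psi)=0$, then $\theta^\alg_{K,S}(\psi)=0$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:formal} i) we may take $S$ minimal. By Lemma~\ref{lem:det} ii) we may suppose that $\psi$ is non-trivial at each prime of $S$, and hence at each prime above $p$. Write $\psi=\phi^c/\phi$, with $\phi$ valued in a $p$-adic field $E$. By Theorem~\ref{thm:HT}, the point $\phi$ lies on a second irreducible component of the nearly ordinary Hecke algebra over $\Lambda$.

Consider the completed local ring at $\phi$ of the union of the two components. Let $R'$ be its subalgebra generated over $\widehat\Lambda_\phi$ by the traces of the Galois representation of \cite{Hi89}. The CM family is primitive, so $R'\neq\widehat\Lambda_\phi$ by strong multiplicity one. Nakayama's lemma gives a surjection $R'\to E[\epsilon]/(\epsilon^2)$ which kills the maximal ideal of $\widehat\Lambda_\phi$. The representation is defined over $R'$, because $\Ind\phi$ is absolutely irreducible. So are its ordinary lines, by Hensel's lemma, because the two local characters at each prime above $p$ are distinct. We obtain a non-zero class in
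\[
H^1(F,{\rm ad}\Ind\phi)=H^1(K,E)\oplus H^1(K,\psi^{-1}).
\]
At $p$ it is upper triangular, and its diagonal is unramified since the weight is constant.

The first component is thus unramified at $p$, and so it vanishes. The second is trivial at $\Sigma^c$. At the finitely many primes $v\nmid p$ where it may ramify, $\psi\cyc$ is non-trivial, because $\psi$ is close to a character of finite order. So the class is unramified at these primes, and it is trivial at those which lie in $S$. Thus $\Sel^*\neq0$, and Lemma~\ref{lem:det} gives $\theta^\alg_{K,S}(\psi)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
By Theorem~\ref{thm:twisted}, it suffices to show that $a=1$. Suppose not, and choose an even $m$ with $a\not\equiv1\pmod m$. Fix $v\in\Sigma^c$. Prescribing the local components of a character $\phi$ of finite order, we find an anticyclotomic $\chi$ of order divisible by $m$ which is trivial at $v$ and non-trivial at the other primes of $\Sigma^c$. Put $\chi'=\chi^a$. Then $\chi'\neq\chi$ and $\chi^2\neq\one$. For $S$ minimal, we have $S(\chi)=S(\chi')=\{v\}$.

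The decomposition group at $v$ has rank at least two in the anticyclotomic quotient of $\Gamma_\infty$. If $K_v\neq\QQ_p$, this is already true of inertia. If $K_v=\QQ_p$, there is a second prime in $\Sigma^c$, since $F\neq\QQ$. For a generator $\varpi$ of a power of $v$, the logarithm of $\varpi/\varpi^c$ at that prime is non-zero, so Frobenius is independent of inertia. Fix $\ell',\ell''\in\Hom(\Gamma_\infty,\ZZ_p)$, negated by $c$, whose restrictions $\ell'_v,\ell''_v$ are independent.

\emph{Step 1: separating $\chi$ from $\chi'$.} We add pairs $r,r^c$ of ultraprimes split in $K^{\rm ab}$. The choices at $r^c$ are transported from $r$, so that $x(r^c)=x^c(r)$. We impose $\ell_r=\ord_r+y\tau_r$ and $\ell_{r^c}=-\ell_r\circ c$, with $y\in\ZZ_p$. We claim that for a suitable set $V$ of such pairs,
\begin{equation}\label{eq:sep}
D(\chi)(\ell'_v,\ell_V)\,D(\chi')(\ell''_v,\ell_V)\neq D(\chi)(\ell''_v,\ell_V)\,D(\chi')(\ell'_v,\ell_V).
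\end{equation}

Impose $\ell'_v$ at $v$. For non-zero $u\in\Sel$ and $\kappa\in\Sel^*$, the classes $u,u^c,\kappa,\kappa^c$ belong to four distinct characters. So some $r$ satisfies $u(r)\kappa(r)+u^c(r)\kappa^c(r)\neq0$, by Lemma~\ref{lem:cheb}. By Lemma~\ref{lem:move} ii), we can add pairs until $\Sel=0$ for both $\chi$ and $\chi'$.

Now apply Lemma~\ref{lem:move} iii) with $q=v$ and $\ell_v^1=\ell''_v$. We get classes $u,\kappa$ for $\chi$ and $u',\kappa'$ for $\chi'$. Add one more pair, with parameter $y$. The derivative at $y=0$ of
\[
\frac{D(\chi)(\ell''_v,\ell_V)}{D(\chi)(\ell'_v,\ell_V)}-\frac{D(\chi')(\ell''_v,\ell_V)}{D(\chi')(\ell'_v,\ell_V)}
\]
is the value at $r$ of $u\kappa+u^c\kappa^c-u'\kappa'-u'^c\kappa'^c$. The classes $u,u^c,u',u'^c$ are linearly independent. This is clear if $\chi'\neq\chi^{-1}$. If $\chi'=\chi^{-1}$, it holds because $u$ and $u'$ are non-zero at $v$, whereas $u^c$ and $u'^c$ are trivial at $\Sigma^c$. The other four classes are non-zero and belong to characters of finite order, unlike these. By Lemma~\ref{lem:cheb}, we can choose $r$ so that the derivative is non-zero. Then \eqref{eq:sep} holds for almost all $y$.

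\emph{Step 2: a contradiction.} The character $\chi$ is non-trivial on $G_{K(\mu_{p^\infty})}$, since $\chi^c\neq\chi$. Lemma~\ref{lem:free} gives a set $T$, with $\chi(t)\neq1$ for $t\in T$, and a class $\widetilde\ell$ which equals $\ell_r$ at the first member $r$ of each pair and vanishes at the primes $r^c$, $v$ and $v^c$. Put $\ell=\widetilde\ell-\widetilde\ell^c$ and $\cS=S\cup T\cup T^c\cup V$. Then $\ell$ restricts to $\ell_V$ at $V$ and to $0$ at $v$. Set
\[
\Xi=\chi(1+Y)^\ell(1+X')^{\ell'}(1+X'')^{\ell''},\qquad g=\theta^\alg_{K,\cS}(\Xi^a),\qquad h=\theta^\alg_{K,\cS}(\Xi).
\]
Let $J(Y)$ be the Jacobian determinant of $(g,h)$ with respect to $(X',X'')$, at $X'=X''=0$. It is a power series with integral coefficients. Both $\ell'$ and $\ell''$ vanish at $V$, so Lemma~\ref{lem:det} ii) computes the leading forms of $g$ and $h$. It shows that the coefficient of $Y^{2\#V}$ in $J$ is a non-zero multiple of the difference of the two sides of \eqref{eq:sep}. Hence $J\neq0$.

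Now let $\zeta\in\mu_{p^\infty}$. For almost all $N$, the character $\psi_N=\chi\zeta^{\ell_N}$ is anticyclotomic, of finite order, and trivial at $v$. It is not trivial, since $\chi$ has even order. Let $g_N$ and $h_N$ be the level $N$ versions of $g$ and $h$ at $Y=\zeta-1$, viewed as functions of $(X',X'')$. Both vanish at the origin, since $\psi_N$ is trivial at $v$. By Theorem~\ref{thm:twisted}, $g_N$ has the same zeros as $\theta_{K,\cS_N}$ on this plane. By Lemma~\ref{lem:ribet}, every zero of $g_N$ near the origin is a zero of $h_N$. So $dg_N\wedge dh_N$ vanishes at the origin. In the limit, $J(\zeta-1)=0$ for every $\zeta$, which contradicts $J\neq0$. \qed

\subsection{Proof of Theorem~\ref{thm:zeros}}
Take $S$ minimal for $\chi$. By Theorem~\ref{thm:main}, $\Katz$ is a non-zero constant times a unit times $\theta^\alg_{K,S}(\chi^{-1}\eta)$, where $\eta$ is the tautological character of $\Gamma_\infty$. For $\psi=\chi^{-1}$, the set $S(\psi)$ consists of the $e$ exceptional primes, and Kummer theory identifies $\cU$ with $\cU_\chi$. By Lemma~\ref{lem:det} ii), there is a constant $C\neq0$ such that
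\[
\Katz\big((1+Y)^\ell\big)\equiv C\,D(\chi^{-1})((\ell_v))\,Y^e\pmod{Y^{e+1}}
\]
for every $\ell\in\Hom(\Gamma_\infty,\ZZ_p)$. This gives i) and ii).

Taking $\ell=\ell_0$ gives $L_\chi^*=C\,D(\chi^{-1})((\ord_v))$. This is non-zero exactly when the valuations are jointly injective on $\cU_\chi$, which is the $\Sigma$-Leopoldt conjecture for $\chi$. In that case, compute $D(\chi^{-1})$ in the basis $(u_v)$. The coefficient of $Y^e$ becomes $L_\chi^*\det(\ell_v(u_{v'}))$, which is the value of $L_\chi^*\mathcal L^{\rm Gal}_\Sigma$ at $\ell$. It is non-zero at $\ell_0$. This proves iii). \qed

\end{document}
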